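# Sharp triangle inequalities for many functions in $L^p$: Hanner's inequality and the Carlen–Frank–Lieb exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hanner's inequality for any number of functions and every $p\ge1$. For independent random signs $\varepsilon_k$,
$$\mathbb E\Big\|\sum\varepsilon_kf_k\Big\|_p^p\le \mathbb E\Big|\sum\varepsilon_k\|f_k\|_p\Big|^p\qquad(p\ge2),$$
and the inequality reverses for $1\le p\le2$. Schechtman proved the case $p\ge3$ in 1995, and the ranges $1<p<2$ and $2<p<3$ had remained open. Our result covers Hilbert-space-valued functions, identifies the equality cases, and has a remainder in terms of Carbery's overlaps with a constant independent of the number of functions. We also determine the optimal exponent in the Carlen–Frank–Lieb triangle inequality for all $n\ge3$ functions and all $p>2$.

## 1. Introduction and results

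There are two well-known sharpenings of the triangle inequality for two functions in $L^p$. The first is Hanner's inequality [Ha], which gives the exact modulus of convexity of $L^p$. The second, proposed by Carbery [Ca], uses the overlap $\|fg\|_{p/2}$. It was proved by Carlen, Frank, Ivanisvili and Lieb [CFIL] and brought to its optimal form by Ivanisvili and Mooney [IM], who asked for extensions to many functions [IM, Question 3].

Each of the two sharpenings has a conjectured sharp form for many functions. We prove both.

Throughout, $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)$ is uniform on $\{-1,1\}^n$ and $\mu$ is an arbitrary measure. We write $H$ for a real Hilbert space with norm $|\cdot|$. This includes $H=\mathbb R$ and $H=\mathbb C$.

### 1.1. Hanner's inequality for many functions

**Theorem 1.** *Let $f_1,\dots,f_n\in L^p(\mu;H)$. If $2\le p<\infty$, then*
$$\mathbb E\Big\|\sum_{k=1}^n\varepsilon_kf_k\Big\|_p^p\ \le\ \mathbb E\Big|\sum_{k=1}^n\varepsilon_k\|f_k\|_p\Big|^p. \tag{1}$$
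*If $1\le p\le2$, the reverse inequality holds.*

Equality holds for real multiples of a single function. So (1) is the best possible bound in terms of the norms $\|f_k\|_p$.

**Previous results.** The scalar case $n=2$ is Hanner's inequality. Schechtman [Sc] proved (1) for real functions and $p\ge3$. The full statement for scalar functions was asserted by Kigami, Okazaki and Takahashi [KOT], but their argument uses Jensen's inequality incorrectly; see [JT, §3.2].

Jenkins and Tkocz [JT] state it as a conjecture, open for $1<p<2$ and $2<p<3$. They prove the analogue in which the signs are replaced by uniform random vectors on $S^{d-1}$, for $p\ge2$, $d\ge2$, and for $1\le p\le2$, $d\ge3$. They conjecture the remaining Steinhaus case $d=2$, $1\le p\le2$.

We prove a stronger, quantitative form of Theorem 1. Put
$$s_p=\operatorname{sgn}(p-2),\qquad c_p=\begin{cases}(p-1)^2/8,&1<p\le4,\\ (p-1)/3,&p>4.\end{cases}$$

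**Theorem 2.** *Let $1<p<\infty$, $p\ne2$, and let $f_1,\dots,f_n\in L^p(\mu;H)$ be nonzero. Set*
$$a_k=\|f_k\|_p,\qquad A=\Big(\sum_k a_k^2\Big)^{1/2},\qquad \gamma_{jk}=\int\Big(\frac{|f_j||f_k|}{a_ja_k}\Big)^{p/2}d\mu\in[0,1].$$
*Then*
$$s_p\Big(\mathbb E\Big|\sum\varepsilon_ka_k\Big|^p-\mathbb E\Big\|\sum\varepsilon_kf_k\Big\|_p^p\Big)\ \ge\ c_p\,s_p\Big(A^p-\int\Big(\sum|f_k|^2\Big)^{p/2}d\mu\Big), \tag{2}$$
*and the right side of (2) is at least*
$$c_p\min\{2,|p-2|\}\;A^{p-4}\sum_{j<k}a_j^2a_k^2\,(1-\gamma_{jk}). \tag{3}$$
*Equality holds in (1) if and only if, at almost every point, the vectors $f_1/a_1,\dots,f_n/a_n$ agree up to sign.*

The $\gamma_{jk}$ are the normalized overlaps $\|f_jf_k\|_{p/2}^{p/2}$ studied in [Ca, CFIL, IM]. For real functions and $p=4$, the left side of (2) is exactly $6\sum_{j<k}a_j^2a_k^2(1-\gamma_{jk})$. We do not claim that $c_p$ is optimal.

The main new ingredient is the following comparison.

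**Theorem 3.** *For all $v_1,\dots,v_n\in H$ and $\lambda\ge0$,*
$$\mathbb E\Big(\Big|\sum\varepsilon_kv_k\Big|-\lambda\Big)_+^2\ \le\ \mathbb E\Big(\Big|\sum\varepsilon_k|v_k|\Big|-\lambda\Big)_+^2 .$$

Comparisons of this kind were known for even test functions with convex second derivative, a class that contains $|t|^p$ for $p\ge3$; see [Pi].

The proofs in [Sc, JT] write a Hessian as a sum over pairs of indices and show that every term has the same sign. For random signs and $p<3$ this is no longer true. We instead identify the whole Hessian with the second variation of a planar Rademacher sum under rotations of its coefficients. Theorem 3 then gives its sign.

**Corollary 4.** *Let $f_1,\dots,f_n\in L^p(\mu)$ be real. The following inequalities hold for $p\ge2$ and reverse for $1\le p\le2$.*

*(a) If $\xi_1,\dots,\xi_n$ are independent symmetric random vectors in $\mathbb R^d$ with finite $p$-th moments, then*
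$$\mathbb E\Big\|\sum\xi_kf_k\Big\|_p^p\le\mathbb E\Big|\sum\xi_k\|f_k\|_p\Big|^p.$$

*(b) If $(g_k)$ is a $1$-unconditional sequence in a real $L^p$ space, then*
$$\int\Big\|\sum f_k(t)g_k\Big\|_p^p\,d\mu(t)\le\Big\|\sum\|f_k\|_p\,g_k\Big\|_p^p.$$

Part (a) contains the main theorem of [JT] and their Steinhaus conjecture. Part (b) says that every $1$-unconditional basic sequence in $L^p$ is $p$-concave with constant one if $p\ge2$, and $p$-convex with constant one if $p\le2$. For $p\ge3$ this is due to Schechtman [Sc].

### 1.2. The Carlen–Frank–Lieb exponent

For scalar $f_1,\dots,f_n\in L^p(\mu)$, not all zero, let
$$\Gamma=\frac{\big\|\binom n2^{-1}\sum_{j<k}|f_jf_k|\big\|_{p/2}^{p/2}}{\frac1n\sum_j\|f_j\|_p^p}\in[0,1].$$
For $n=2$ this is the parameter $\Gamma_p$ of [IM].

**Theorem 5.** *Let $n\ge3$ and $p>2$. Then*
$$\Big\|\sum_jf_j\Big\|_p^p\le\big(1+(n-1)\Gamma^{\beta}\big)^{p-1}\sum_j\|f_j\|_p^p, \tag{4}$$
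*where*
$$\beta=\beta(n,p)=\frac{\log(n-1)-\log(n-2)}{(\frac p2-1)\log n+\log(n-1)-\frac p2\log(n-2)}.$$
*The inequality is false for every larger exponent.*

**Previous results.** Carlen, Frank and Lieb [CFL] proved (4) with the smaller exponent $2n/(2n+(p-2)(2n-1))$. They showed that the exponent cannot exceed $\beta(n,p)$ and gave numerical evidence for this value on a family of examples. Chen, de Dios Pont, Ivanisvili, Madrid and Wang [CDIMW] proved Theorem 5 for $n=3$, $p\ge3$, and left the other cases open. A different many-function inequality proposed by Carbery, involving the operator norm of a matrix of overlaps, was proved in [CIMW].

Sections 2–4 prove Theorems 1–3 and Corollary 4. Section 5 is independent of them and proves Theorem 5.

## 2. The comparison theorem

**Lemma 6.** *Let $e_1,\dots,e_n$ be any unit vectors in $\mathbb R^d$. There is a linear map $\mathcal R$ from real functions on $\{-1,1\}^n$ to $\mathbb R^d$-valued functions on $\{-1,1\}^n$ such that*
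$$\mathcal R\varepsilon_k=\varepsilon_ke_k,\qquad \max|\mathcal R\varphi|\le\max|\varphi|,\qquad \mathbb E|\mathcal R\varphi|^2\le\mathbb E\varphi^2 .$$

The construction uses Gaussian sign rounding, familiar from proofs of Grothendieck's inequality; compare [Ri].

*Proof.* Let $G$ be a standard Gaussian vector in $\mathbb R^d$ and let $\kappa=\sqrt{\pi/2}$. Then $\kappa\,\mathbb E|\langle G,e\rangle|=1$ for every unit vector $e$. Testing against unit vectors gives
$$|\kappa\,\mathbb E[ZG]|\le\|Z\|_\infty \tag{5}$$
for every bounded real random variable $Z$.

Let $\sigma_k=\operatorname{sgn}\langle G,e_k\rangle$, which is $\pm1$ almost surely. Define
$$\mathcal R\varphi(\varepsilon)=\kappa\,\mathbb E_G\big[\varphi(\sigma_1\varepsilon_1,\dots,\sigma_n\varepsilon_n)\,G\big].$$
The bound on $\max|\mathcal R\varphi|$ follows from (5).

For a Walsh function $w_E=\prod_{k\in E}\varepsilon_k$ we have
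$$\mathcal Rw_E=w_E\,m_E,\qquad m_E=\kappa\,\mathbb E\Big[G\prod_{k\in E}\sigma_k\Big].$$
By (5) again, $|m_E|\le1$. Parseval's identity gives
$$\mathbb E|\mathcal R\varphi|^2=\sum_E\widehat\varphi(E)^2|m_E|^2\le\mathbb E\varphi^2 .$$

Finally, the component of $G$ orthogonal to $e_k$ is centered and independent of $\sigma_k$. Hence $m_{\{k\}}=\kappa\,\mathbb E|\langle G,e_k\rangle|\,e_k=e_k$. ∎

**Proof of Theorem 3.** We may assume that $H=\mathbb R^d$ and write $v_k=|v_k|e_k$ with unit vectors $e_k$. Put
$$S=\sum\varepsilon_k|v_k|,\qquad V=\sum\varepsilon_kv_k=\mathcal RS.$$
Let $\varphi=\max\{-\lambda,\min\{S,\lambda\}\}$ and $\psi=S-\varphi$. Then $|\varphi|\le\lambda$ and $|\psi|=(|S|-\lambda)_+$. By Lemma 6,
$$|V|\le|\mathcal R\varphi|+|\mathcal R\psi|\le\lambda+|\mathcal R\psi|.$$
Therefore
$$\mathbb E(|V|-\lambda)_+^2\le\mathbb E|\mathcal R\psi|^2\le\mathbb E\psi^2=\mathbb E(|S|-\lambda)_+^2.\qquad∎$$

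With $S$ and $V$ as above, define for $p>1$, $p\ne2$,
$$J(p)=\frac{\mathbb E|S|^p-\mathbb E|V|^p}{p(p-1)(p-2)} .$$

**Lemma 7.** *We have $J(p)\ge0$, with equality only if $v_1,\dots,v_n$ lie on one line through the origin. If $p<4$ and $\vartheta=2/(6-p)$, then*
$$J(4)\le J(p)^{\vartheta}J(6)^{1-\vartheta}. \tag{6}$$

*Proof.* For $x\ge0$, direct integration gives
$$\frac{2x^p}{p(p-1)(p-2)}=\begin{cases}\displaystyle\int_0^\infty(x-\lambda)_+^2\,\lambda^{p-3}\,d\lambda,&p>2,\\[3mm] \displaystyle\int_0^\infty\big((x-\lambda)_+^2-x^2\big)\lambda^{p-3}\,d\lambda,&1<p<2.\end{cases}$$
Since $\mathbb ES^2=\mathbb E|V|^2$, in both cases
$$J(p)=\frac12\int_0^\infty\Delta(\lambda)\,\lambda^{p-3}\,d\lambda,\qquad \Delta(\lambda)=\mathbb E(|S|-\lambda)_+^2-\mathbb E(|V|-\lambda)_+^2 .$$
By Theorem 3, $\Delta\ge0$. Thus $J(p)\ge0$, and (6) is Hölder's inequality, because $4=\vartheta p+6(1-\vartheta)$.

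If $J(p)=0$, then the continuous function $\Delta$ vanishes identically. So $J(4)=0$, that is,
$$0=\mathbb ES^4-\mathbb E|V|^4=4\sum_{j<k}\big(|v_j|^2|v_k|^2-\langle v_j,v_k\rangle^2\big).$$
This forces the $v_k$ to be collinear. ∎

## 3. Concavity

Call $a\in(0,\infty)^n$ *generic* if $S=\sum a_k\varepsilon_k$ is nonzero for every choice of signs. For $u\in\mathbb R^n$ put
$$W=\sum_{j<k}a_ja_k\,\varepsilon_j\varepsilon_k\,(u_j-u_k)^2,\qquad \mathcal E=\sum_{j<k}a_j^2a_k^2\,(u_j-u_k)^2 .$$
We write $|a|$ for the Euclidean norm of $a$.

**Proposition 8.** *Let $p>1$, $p\ne2$. For all generic $a$ and all $u\in\mathbb R^n$,*
$$\frac{p-1}{p-2}\,\mathbb E\big[|S|^{p-2}W\big]\ \ge\ c_p\,|a|^{p-4}\,\mathcal E. \tag{7}$$

*Proof.* By homogeneity we may assume $|a|=1$. If $\mathcal E=0$, then $u$ is constant and $W=0$. So assume $\mathcal E>0$.

*Case $p\le4$.* Apply Lemma 7 in $H=\mathbb C$ to $v_k=a_ke^{itu_k}$, and write $V_t$ and $J_t$ for the resulting $V$ and $J$. As $t\to0$,
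$$|V_t|^2=\sum_{j,k}a_ja_k\varepsilon_j\varepsilon_k\cos\big(t(u_j-u_k)\big)=S^2-t^2W+O(t^4).$$
Since $S$ never vanishes, for every $q>1$ we get
$$|V_t|^q=|S|^q-\tfrac q2\,t^2|S|^{q-2}W+O(t^4).$$
Hence, for $q>1$, $q\ne2$,
$$I(q):=\frac{\mathbb E[|S|^{q-2}W]}{(q-1)(q-2)}=\lim_{t\to0}\frac{2J_t(q)}{t^2}.$$
So $I\ge0$, and $I$ satisfies (6).

For $j\ne k$, expanding the powers gives
$$\mathbb E[S^2\varepsilon_j\varepsilon_k]=2a_ja_k,\qquad \mathbb E[S^4\varepsilon_j\varepsilon_k]=a_ja_k\,(12-8a_j^2-8a_k^2)\le12a_ja_k .$$
Thus $I(4)=\mathcal E/3$ and $I(6)\le3\mathcal E/5$. Now (6) yields
$$I(p)\ge\frac{\mathcal E}{3}\Big(\frac59\Big)^{(4-p)/2}\ge\frac{\mathcal E}3\Big(\frac59\Big)^{3/2}\ge\frac{\mathcal E}8 ,$$
which also holds for $p=4$. The left side of (7) equals $(p-1)^2I(p)$, so (7) follows.

*Case $p>4$.* Let $q=p-2>2$. Fix $j\ne k$, and put
$$Y=\sum_{l\ne j,k}a_l\varepsilon_l,\qquad F(b)=\mathbb E|Y+b|^q.$$
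For $b\ge0$, the symmetry of $Y$ gives $\mathbb E[Y|Y+b|^{q-2}]\ge0$. Hence $F'(b)\ge qb\,\mathbb E|Y+b|^{q-2}$, and
$$\mathbb E[|S|^q\varepsilon_j\varepsilon_k]=\tfrac12\big(F(a_j+a_k)-F(|a_j-a_k|)\big)\ge q\,a_ja_k\,\mathbb E|Z|^{q-2}.$$
Here $Z=Y+U$, where $U\ge0$ is independent of $Y$ and $U^2$ is uniform on $[(a_j-a_k)^2,(a_j+a_k)^2]$.

We have $\mathbb EU^2=a_j^2+a_k^2$, $U^2\le2\,\mathbb EU^2$ and $\mathbb EY^4\le3(\mathbb EY^2)^2$. It follows that $\mathbb EZ^2=1$ and $\mathbb EZ^4\le3$. By Hölder's inequality, $\mathbb E|Z|^s\ge1$ for $s\ge2$, and $\mathbb E|Z|^s\ge3^{(s-2)/2}\ge\frac13$ for $0<s<2$. Therefore
$$\mathbb E[|S|^{p-2}\varepsilon_j\varepsilon_k]\ge\tfrac13(p-2)\,a_ja_k.$$
Multiplying by $a_ja_k(u_j-u_k)^2$ and summing over $j<k$ gives (7). ∎

On $[0,\infty)^n$ define the continuous, one-homogeneous functions
$$\Phi(x)=\mathbb E\Big|\sum\varepsilon_kx_k^{1/p}\Big|^p,\qquad \Psi(x)=\Big(\sum x_k^{2/p}\Big)^{p/2}.$$

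**Proposition 9.** *For $p>1$, $p\ne2$, the function $B=s_p(\Phi-c_p\Psi)$ is concave on $[0,\infty)^n$.*

*Proof.* Let $a$ be generic. Every line through $(a_1^p,\dots,a_n^p)$ can be written as $x_k(t)=a_k^p(1+ptu_k)$ for some $u\in\mathbb R^n$. At $t=0$, the first two derivatives of $x_k(t)^{1/p}$ are $a_ku_k$ and $(1-p)a_ku_k^2$.

Put $S_i=\sum_k a_ku_k^i\varepsilon_k$ for $i=1,2$. Then $SS_2-S_1^2=W$, and at $t=0$,
$$\frac{d^2}{dt^2}\Phi(x(t))=p(p-1)\,\mathbb E\big[|S|^{p-2}(S_1^2-SS_2)\big]=-p(p-1)\,\mathbb E\big[|S|^{p-2}W\big].$$
This is the Hessian formula of [Sc, JT]. Similarly, at $t=0$,
$$\frac{d^2}{dt^2}\Psi(x(t))=p(p-2)|a|^{p-4}\Big(\Big(\sum a_k^2u_k\Big)^2-|a|^2\sum a_k^2u_k^2\Big)=-p(p-2)|a|^{p-4}\mathcal E .$$
By Proposition 8,
$$\frac{d^2}{dt^2}B(x(t))\Big|_{t=0}=-p\,|p-2|\Big(\frac{p-1}{p-2}\,\mathbb E[|S|^{p-2}W]-c_p|a|^{p-4}\mathcal E\Big)\le0 .$$

It remains to pass through the non-generic points. Take a segment $x(t)$, $0\le t\le1$, in $(0,\infty)^n$ such that $(x_k(0)^{1/p})_k$ is generic. For each choice of signs, the function $\sum\varepsilon_kx_k(t)^{1/p}$ is real analytic near $[0,1]$ and nonzero at $t=0$. So it has finitely many zeros in $[0,1]$.

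Since $p>1$, the function $B(x(t))$ is $C^1$. Its second derivative exists and is nonpositive outside a finite set, so it is concave. Every segment in $[0,\infty)^n$ is a limit of such segments, and $B$ is continuous. ∎

## 4. Proofs of Theorems 1 and 2 and Corollary 4

**Proof of (2).** We integrate as in [IM, Lemma 3.1]. Let
$$X=(|f_1|^p,\dots,|f_n|^p),\qquad N=\sum|f_k|^p.$$
Apply Jensen's inequality to $B(X/N)$ with respect to the probability measure $N\,d\mu/\int N\,d\mu$. By Proposition 9 and homogeneity,
$$\int B(X)\,d\mu\le B(a_1^p,\dots,a_n^p).$$
Written out, this is
$$s_p\Big(\mathbb E\Big|\sum\varepsilon_ka_k\Big|^p-\int\Phi(X)\,d\mu\Big)\ge c_p\,s_p\Big(A^p-\int\Big(\sum|f_k|^2\Big)^{p/2}d\mu\Big). \tag{8}$$
Lemma 7, applied at each point, gives
$$s_p\Big(\Phi(X)-\mathbb E\Big|\sum\varepsilon_kf_k\Big|^p\Big)\ge0. \tag{9}$$
Adding the integral of (9) to (8) proves (2).

**Proof of (3).** Put $\pi_k=a_k^2/A^2$, so that $\sum\pi_k=1$, and define
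$$M_r=\sum_k\pi_k\Big(\frac{|f_k|}{a_k}\Big)^r,\qquad \gamma=\sum_{j,k}\pi_j\pi_k\gamma_{jk}\in(0,1],\qquad Q=\int M_2^{p/2}\,d\mu.$$
Then $\int M_p\,d\mu=1$ and $\int M_{p/2}^2\,d\mu=\gamma$. The right side of (2) equals $c_pA^p\,s_p(1-Q)$. We use Hölder's inequality first in $k$ and then in $\mu$.

- If $p\ge4$, then $M_2^{p/2}\le M_{p/2}^2$. So $Q\le\gamma$.
- If $2<p<4$, then $M_2^{p/2}\le M_p^{2-p/2}\,(M_{p/2}^2)^{p/2-1}$. So $Q\le\gamma^{p/2-1}\le1-\frac{p-2}2(1-\gamma)$.
- If $1<p<2$, then $M_p\le(M_2^{p/2})^{2/(4-p)}(M_{p/2}^2)^{(2-p)/(4-p)}$. So $Q\ge\gamma^{p/2-1}\ge1+\frac{2-p}2(1-\gamma)$.

In all cases $s_p(1-Q)\ge\frac12\min\{2,|p-2|\}\,(1-\gamma)$. Since $\gamma_{kk}=1$,
$$1-\gamma=2A^{-4}\sum_{j<k}a_j^2a_k^2(1-\gamma_{jk}),$$
and (3) follows.

**Equality cases.** Suppose equality holds in (1). By (2) and (3), every $\gamma_{jk}$ equals $1$. By the equality case of the Cauchy–Schwarz inequality, the functions $|f_k|/a_k$ coincide almost everywhere.

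The left side of (8) and the integral of (9) are nonnegative and add up to zero. So (9) is an equality almost everywhere. By Lemma 7, the vectors $f_k$ are collinear at almost every point. Hence the vectors $f_k/a_k$ agree up to sign. The converse follows from the symmetry of the signs. This completes the proof of Theorem 2. ∎

**Proof of Theorem 1.** Discard any zero functions. For $p\ne1,2$, apply Theorem 2. For $p=2$, both sides equal $\sum\|f_k\|_2^2$.

For $p=1$, letting $p\downarrow1$ in Lemma 7 gives $\mathbb E|\sum\varepsilon_kf_k|\ge\mathbb E\big|\sum\varepsilon_k|f_k|\big|$ at each point. Integrate this and use $\int|g|\,d\mu\ge|\int g\,d\mu|$. ∎

**Proof of Corollary 4.** Let $p\ge2$; for $p\le2$ all inequalities reverse. For real numbers $y_k$, Theorem 1 gives
$$\mathbb E\int\Big|\sum\varepsilon_ky_kf_k\Big|^pd\mu\le\mathbb E\Big|\sum\varepsilon_ky_k\|f_k\|_p\Big|^p .$$

For (a), take $y_k=\langle\xi_k,G\rangle$ with $G$ an independent standard Gaussian vector, and average. The claim follows because $\mathbb E|\langle z,G\rangle|^p$ is a constant multiple of $|z|^p$, and $(\varepsilon_k\xi_k)$ has the same law as $(\xi_k)$.

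For (b), take $y_k=g_k(\omega)$, integrate in $\omega$, and use unconditionality. ∎

## 5. Proof of Theorem 5

Put $m=n-1\ge2$ and $\tau=1-2/p\in(0,1)$. For $0\le t<m^2$ define
$$D(t)=\log\Big(1+\frac tm\Big),\qquad L(t)=-\log\Big(1-\frac t{m^2}\Big),$$
$$\theta=\frac{D(1)}{D(1)+L(1)},\qquad h=(1-\theta)D-\theta L,\qquad K=L-\tau h .$$
Then $h$ is concave, $h(0)=h(1)=0$, and $K$ is convex. Since $D(1)+L(1)=\log\frac m{m-1}$, the definition of $\beta$ reads
$$\frac1\beta=\frac p2(1+\tau\theta)=1+(p-2)\frac{1+\theta}2 . \tag{10}$$

### Step 1. Bounds for $h$ and $K'$

Differentiating gives
$$h'(t)=(t_0-t)\rho(t),\qquad t_0=m^2-\theta m(m+1),\qquad \rho(t)=\frac1{(m+t)(m^2-t)} .$$
The function $\rho$ is decreasing on $[0,1]$, because $m^2-m\ge2$. Since $\int_0^1h'=0$,
$$t_0=\frac{\int_0^1t\rho(t)\,dt}{\int_0^1\rho(t)\,dt}\le\frac12 . \tag{11}$$

Let $0<x<1$. Insert the formula in (11) into $h(x)=\int_0^x(t_0-s)\rho(s)\,ds$. The integral over $[0,x]^2$ cancels by antisymmetry, and we obtain
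$$\begin{aligned}h(x)\int_0^1\rho&=\int_0^x\!\!\int_x^1(t-s)\rho(s)\rho(t)\,dt\,ds\ \le\ \rho(0)\,x\int_x^1\Big(t-\frac x2\Big)\rho(t)\,dt\\&\le\rho(0)\,\frac x2\int_x^1\rho\ \le\ \rho(0)\,\frac{x(1-x)}2\int_0^1\rho .\end{aligned}$$
The middle inequality is Chebyshev's integral inequality: $\rho$ decreases, while $t-x/2$ increases and has mean $\frac12$ on $[x,1]$. Thus
$$h(x)\le\frac{x(1-x)}{2m^3}. \tag{12}$$

Also, by (11),
$$K'(x)=\frac1{m^2-x}\Big(1-\tau\,\frac{t_0-x}{m+x}\Big)\ge\frac{m-(\frac12-x)_+}{m^3}\ge\frac{1+\sqrt x}{m^3}. \tag{13}$$
The last step uses $m\ge2$ and $\sqrt x+(\frac12-x)_+\le1$.

### Step 2. The inequality for numbers

We prove (4) on a one-point measure space, that is, for numbers $z_1,\dots,z_n\ge0$. Write $\Gamma(z)$ for the corresponding value of $\Gamma$. If only one $z_j$ is nonzero, then $\Gamma(z)=0$ and equality holds. Otherwise normalize so that $\sum z_j=n$, and define $x$ and $y$ by
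$$\frac1n\sum z_j^2=1+\frac xm,\qquad \frac1n\sum z_j^p=\Big(1+\frac ym\Big)^{p-1}.$$
The numbers $1+x/m$ and $1+y/m$ are the power means of orders $1$ and $p-1$ of the $z_j$, with weights $z_j/n$. Also $x/m=\frac1n\sum(z_j-1)^2$ and $\max z_j<n$. Hence $0\le x\le y<m^2$.

Since $\binom n2^{-1}\sum_{j<k}z_jz_k=1-x/m^2$, we have
$$-\log\Gamma(z)=\tfrac p2L(x)+(p-1)D(y)\ge0 .$$
Inequality (4) says that $n\le(1+m\Gamma(z)^\beta)(1+y/m)$, that is, $\Gamma(z)^\beta\ge e^{-L(y)-D(y)}$. By (10), this is equivalent to
$$L(x)\le K(y). \tag{14}$$

If $x\ge1$, then $y\ge1$, so $h(y)\le0$ by concavity and (14) holds. If $x=0$, then all $z_j$ equal $1$ and $y=0$. So assume $0<x<1$ and put $r=\sqrt x$. We claim that
$$y-x\ge\frac\tau2\,x\,(1-r). \tag{15}$$
Given (15), the convexity of $K$ together with (12) and (13) gives
$$K(y)\ge K(x)+K'(x)(y-x)\ge L(x)-\tau\,\frac{x(1-x)}{2m^3}+\frac{1+r}{m^3}\cdot\frac\tau2\,x(1-r)=L(x),$$
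which is (14).

### Step 3. Proof of (15)

By the Cauchy–Schwarz inequality,
$$(z_j-1)^2=\Big(\sum_{k\ne j}(z_k-1)\Big)^2\le m\Big(\frac{nx}m-(z_j-1)^2\Big).$$
So $z_j\ge\alpha:=1-r>0$ for every $j$; this is the Laguerre–Samuelson bound. Put $\omega=1+r/m$. The vector $(\alpha,\omega,\dots,\omega)$ has the same sum and the same sum of squares as $z$.

Let $P$ be the quadratic polynomial that agrees with $t^p$ at $\alpha$ and is tangent to it at $\omega$. Since $(t^p)'''>0$, the Hermite remainder formula shows that $t^p-P(t)$ has the sign of $(t-\alpha)(t-\omega)^2$ for $t>0$. Hence
$$\sum z_j^p\ge\sum P(z_j)=P(\alpha)+mP(\omega)=\alpha^p+m\omega^p. \tag{16}$$

Let $\eta$ be a random variable equal to $\alpha/(1+x/m)$ with probability $\alpha/n$, and to $\omega/(1+x/m)$ with probability $m\omega/n$. Direct computation gives
$$\mathbb E\eta=1,\qquad \max\eta=\frac{m+r}{m+x},\qquad \operatorname{Var}\eta=\frac{x(1-r)(m+r)}{(m+x)^2}.$$
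Since $(t\log t)''=1/t$, Taylor's formula at $t=1$ gives
$$\mathbb E[\eta\log\eta]\ge\frac{\operatorname{Var}\eta}{2\max\eta}=\frac{x(1-r)}{2(m+x)} .$$
By (16), and by Jensen's inequality for the probability measure $\eta\,d\mathbb P$,
$$\Big(\frac{m+y}{m+x}\Big)^{p-1}\ge\mathbb E\eta^{p-1}\ge\exp\big((p-2)\,\mathbb E[\eta\log\eta]\big).$$
Therefore
$$\frac{y-x}{m+x}\ge\log\frac{m+y}{m+x}\ge\frac{p-2}{p-1}\cdot\frac{x(1-r)}{2(m+x)} .$$
As $\frac{p-2}{p-1}\ge\tau$, this proves (15).

### Step 4. Integration and optimality

The passage from numbers to functions is due to [CDIMW]; we include it for completeness. Let $\psi(t)=(1+mt^\beta)^{p-1}$. On $(0,1]$, the sign of $\psi''$ is that of
$$\beta-1+mt^\beta\big((p-1)\beta-1\big),$$
which is affine in $t^\beta$. At $t=0$ it is negative by (10). At $t=1$ it is nonpositive exactly when $1/\beta\ge1+(p-2)m/n$. By (10), this means $\theta\ge\frac{m-1}{m+1}$, or equivalently $t_0\le m$, which holds by (11). So $\psi$ is concave on $[0,1]$.

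Let $z=(|f_1|,\dots,|f_n|)$ and $d\nu=\sum|f_j|^p\,d\mu\big/\sum\|f_j\|_p^p$. Then $\nu$ is a probability measure and $\int\Gamma(z)\,d\nu=\Gamma$. By Step 2 and Jensen's inequality,
$$\frac{\|\sum f_j\|_p^p}{\sum\|f_j\|_p^p}\le\int\psi(\Gamma(z))\,d\nu\le\psi(\Gamma).$$
This is (4).

For optimality, take $f_1=\dots=f_{n-1}=1$ and $f_n=0$ on a probability space, a form of the example in [CFL]. Then $x=y=1$, so (14) and (4) are equalities, while $0<\Gamma<1$. No larger exponent is possible. ∎
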